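\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst,enumitem,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\pagestyle{plain}

\title{On P\'olya's inequalities on nonpositively curved surfaces of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study P\'olya's eigenvalue conjecture on discs and annuli with a metric $\mathrm{d}r^2+f(r)^2\mathrm{d}\theta^2$, where $f$ is an arbitrary profile with $f'\ge 1$. This class contains every rotationally symmetric disc of nonpositive curvature and every circular membrane whose density is radially nondecreasing. Firstly, we prove the Dirichlet inequality $\lambda_j\ge 4\pi j/|M|$ for all $j$ on the whole class. The proof uses a decreasing energy for the radial equation with complex angular momentum. Secondly, we prove the Neumann inequality $\mu_j\le 4\pi j/|M|$ for all $j$ when $f'^2-ff''\ge1$, which holds on discs whose curvature is nonpositive and radially nondecreasing. On the whole class we obtain it with $j+1$ in place of $j$ on the right. Finally, we prove the Neumann inequality on sectors of any opening angle in any surface of revolution, and the Dirichlet inequality on such sectors when $f'\ge0$.
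\end{abstract}

{\bf Keywords:} P\'olya's conjecture; surfaces of revolution; nonpositive curvature; inhomogeneous membranes; Jost function; trace inequalities

\section{Introduction}

The eigenvalue problem
\[
-\Delta_g\varphi=\lambda\varphi
\]
on a compact surface $(M,g)$ with boundary describes the vibrations of a membrane. We write $0<\lambda_1\le\lambda_2\le\cdots$ for its Dirichlet eigenvalues, $0=\mu_0<\mu_1\le\cdots$ for its Neumann eigenvalues, and $|M|$ for the area. By Weyl's law, both $\lambda_j$ and $\mu_j$ are asymptotic to $4\pi j/|M|$. P\'olya \cite{Polya1,Polya2} conjectured that for planar domains the Weyl term separates the two spectra:
\begin{equation}\label{Polya}
\mu_j\le\frac{4\pi j}{|M|}\le\lambda_j,\qquad j=1,2,\dots
\end{equation}
For domains that tile the plane, this is due to P\'olya \cite{Polya2} and Kellner \cite{Kellner}. For general domains, Berezin \cite{Berezin}, Li and Yau \cite{LiYau} and Kr\"oger \cite{Kroger} proved averaged versions with the sharp constant.

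In the flat case there has been rapid progress. Filonov, Levitin, Polterovich and Sher proved \eqref{Polya} for the disc and its sectors \cite{FLPS1}, and the Dirichlet inequality for annuli \cite{FLPS2}. They combined bounds on Bessel phase functions with lattice point counting, with computer assistance in part. Dai and Sun settled the Neumann problem on annuli \cite{DS1} and obtained quantitative bounds on annular sectors \cite{DS2}. Li \cite{Li1,Li2} treated spherical shells. Short proofs and exact counting formulas for the disc are given in \cite{Baur1,Basel,DiskII}. Tang and Wang proved the Dirichlet inequality for all bounded simply connected planar domains (see the account in \cite{DS2}), and Baur \cite{Baur2} found an exact Weyl formula for Jordan domains.

On curved surfaces \eqref{Polya} can fail, and one asks for which geometries it survives. It holds on the two-dimensional hemisphere by B\'erard and Besson \cite{BB}; see also \cite{FMS}. Dai and Zhao \cite{DZ} studied balls in hyperbolic space. Freitas and Salavessa \cite{FS} proved it for sufficiently thin sectors of domains of revolution, including geodesic discs of constant curvature. For products and cylinders we refer to \cite{FW,HW}.

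Nonpositive curvature is a natural condition to try. On a simply connected surface it implies the Euclidean isoperimetric inequality, and also the Euclidean bounds for the lowest eigenvalues, by the work of Nehari \cite{Nehari} and Bandle \cite{Bandle}. To our knowledge, however, \eqref{Polya} has remained open on nonpositively curved discs of variable curvature, even under rotational symmetry. In that case the radial equation has no explicit solutions, and the estimates for Bessel functions used in \cite{FLPS1,FLPS2,DS1} are not available.

In this paper, a \emph{surface of revolution} is a surface $M$ with metric
\begin{equation}\label{metric}
g=\mathrm{d}r^2+f(r)^2\mathrm{d}\theta^2,\qquad r_0\le r\le r_1,\quad \theta\in\mathbb{R}/2\pi\mathbb{Z},
\end{equation}
of one of two types. For an \emph{annulus}, $f$ is smooth and positive on $[r_0,r_1]$. For a \emph{disc}, $r_0=0$, $f>0$ on $(0,r_1]$, and $g$ extends smoothly over the pole, so that $f(0)=0$ and $f'(0)=1$. The Gaussian curvature is $K=-f''/f$. Our main hypothesis is
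\begin{equation}\label{H}
f'\ge1\quad\text{on } [r_0,r_1].
\end{equation}
On a disc we have $2\pi f'(r)=2\pi-\int_{B_r}K\dd v_g$, where $B_r$ is the geodesic disc about the pole. Thus \eqref{H} says that each $B_r$ has nonpositive total curvature. In particular $K$ may change sign.

Our first result settles the Dirichlet problem on this class.

\begin{theorem}\label{thm-D}
Let $M$ be a surface of revolution satisfying \eqref{H}. Then
\[
\lambda_j\ge\frac{4\pi j}{|M|},\qquad j=1,2,\dots
\]
\end{theorem}

For the Neumann problem we have the following result.

\begin{theorem}\label{thm-N}
Let $M$ be a surface of revolution satisfying \eqref{H}.
\begin{enumerate}[label=\roman*), leftmargin=*]
\item For every $j\ge1$, we have $\mu_j\le 4\pi(j+1)/|M|$.
\item Assume in addition that $f'^2-ff''\ge1$ on $[r_0,r_1]$, or that $f'\ge2$ on $[r_0,r_1]$. Then
\[
\mu_j\le\frac{4\pi j}{|M|},\qquad j=1,2,\dots
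\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part i) has the Weyl constant, but it misses P\'olya's Neumann inequality by one index. We do not know whether the extra assumption in part ii) can be removed. Our arguments also do not cover nonpositively curved surfaces without rotational symmetry.
\end{remark}

\begin{remark}
Some lower bound on $f'$ is needed in both theorems. On the flat cylinder $f\equiv1$ of length $h$, we have $\lambda_1|M|=2\pi^3/h$, which is less than $4\pi$ for $h>\pi^2/2$. The same cylinder has only $\lceil h/\pi\rceil$ Neumann eigenvalues below $1$, while the Weyl term is $h/2$. So Theorem \ref{thm-N} i) also fails for large $h$.
\end{remark}

In terms of curvature, the two theorems give the following statement.

\begin{corollary}\label{cor-K}
Let $M$ be a rotationally symmetric disc with $K\le0$, or an annulus between two concentric circles in such a disc. Then
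\[
\mu_{j-1}\le\frac{4\pi j}{|M|}\le\lambda_j,\qquad j=1,2,\dots
\]
If moreover $K$ is a nondecreasing function of $r$ on the disc, then both inequalities in \eqref{Polya} hold.
\end{corollary}

The case of constant $K$ includes the Euclidean results of \cite{FLPS1,FLPS2,DS1} for discs and annuli, which thus receive a common proof without special functions.

Next we consider inhomogeneous membranes. Here no regularity of the density is needed.

\begin{corollary}\label{cor-rho}
Let $\Omega\subset\mathbb{R}^2$ be a disc or an annulus centered at the origin. Let $\rho$ be a bounded nondecreasing function of $|x|$ with $\inf\rho>0$. Then the Dirichlet and Neumann eigenvalues of $-\Delta\varphi=\lambda\rho\varphi$ in $\Omega$ satisfy
\[
\mu_{j-1}\le\frac{4\pi j}{\int_\Omega\rho\dd x}\le\lambda_j,\qquad j=1,2,\dots
\]
\end{corollary}

Finally, for $0<\Theta\le2\pi$ let $S_\Theta=\{r_0<r<r_1,\ 0<\theta<\Theta\}\subset M$. The next theorem needs no thinness assumption of the kind used in \cite{FS}.

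\begin{theorem}\label{thm-S}
Let $M$ be any surface of revolution and let $0<\Theta\le2\pi$. Then
\[
\mu_j(S_\Theta)\le\frac{4\pi j}{|S_\Theta|},\qquad j=1,2,\dots
\]
If $f'\ge0$, then also $\lambda_j(S_\Theta)\ge4\pi j/|S_\Theta|$ for all $j\ge1$.
\end{theorem}

We describe the method. After a conformal change to the cylinder, we fix $\lambda$ and treat the angular momentum $k$ as the spectral parameter. The Dirichlet count is then controlled by the positive zeros $\nu_j$ of a Jost function $F(k)$, each of which accounts for fewer than $2\nu_j+1$ eigenvalues. The main point is that \eqref{H} forces $|F|\le1$ on the half-plane $\re k\ge-\frac12$. Dividing by a Blaschke product gives
\[
\sum_j(2\nu_j+1)\le\frac{\lambda|M|}{4\pi}.
\]
Thus the shift of the half-plane by $\frac12$ pays exactly for the rounding of $\nu_j$ to an integer.

Several ingredients have precedents. Zeros of Bessel functions with respect to their order were used for the flat disc in \cite{Baur1}. Trace formulas for Jost functions go back to Zakharov and Faddeev \cite{ZF}. Taimanov \cite{Taimanov} used their Dirac analogue to bound the Willmore energy of spheres with rotationally symmetric potential. For the Neumann problem we use the reverse Lieb--Thirring inequality of Glaser, Grosse and Martin \cite{GGM} and Schmincke \cite{Schmincke}. We also use a Darboux transformation, in the spirit of Payne's use of derivatives of Dirichlet eigenfunctions as Neumann trial functions \cite{Payne}.

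The paper is organized as follows. Section 2 reduces the counting problem to two operators on a half-line. Section 3 proves two trace inequalities and deduces Theorem \ref{thm-D}. Section 4 proves Theorem \ref{thm-N} and the two corollaries, and Section 5 treats sectors. The expansion of the Jost functions for large $k$ is derived in Appendix A.

\section{Geometric and analytic settings}

\subsection{Conformal coordinates}

Fix $\lambda>0$. We use the counting functions
\[
N_D(\lambda)=\#\{j\ge1:\lambda_j<\lambda\},\qquad N_N(\lambda)=\#\{j\ge0:\mu_j<\lambda\}.
\]
They are the maximal dimensions of subspaces of $H^1_0$ and $H^1$, respectively, on which the form
\[
Q(\varphi)=\int\left(|\nabla\varphi|^2-\lambda|\varphi|^2\right)\mathrm{d}v_g
\]
is negative definite.

Put $t=-\int_r^{r_1}\mathrm{d}s/f(s)$, so that $g=f^2(\mathrm{d}t^2+\mathrm{d}\theta^2)$. A dot denotes $\mathrm{d}/\mathrm{d}t$, while $f'$ and $f''$ always denote derivatives in $r$. For an annulus, $t$ ranges over a compact interval, which we call $[a,0]$. For a disc, $t$ ranges over $(-\infty,0]$, and we let $a<0$ be arbitrary. On $[a,0]$ define
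\begin{equation}\label{def-V}
V=\lambda f^2,\qquad p=\frac{\dot V}{2V}=f',\qquad I=\frac12\int_a^0V\dd t .
\end{equation}
Then $V$ is smooth and positive on $[a,0]$, and $\dot p=ff''$. Moreover,
\begin{equation}\label{I}
I=\frac{\lambda|M|}{4\pi}\ \text{ for an annulus},\qquad I\uparrow\frac{\lambda|M|}{4\pi}\ \text{ as } a\to-\infty \text{ for a disc}.
\end{equation}

\subsection{Operators on the half-line}

Extend $V$ by zero to $t<a$. For $k\ge0$ and $u\in H^1(-\infty,0)$ let
\[
q_k(u)=\int_{-\infty}^0\left(|\dot u|^2+(k^2-V)|u|^2\right)\mathrm{d}t .
\]
Let $H_D$ and $H_N$ be the operator $-\mathrm{d}^2/\mathrm{d}t^2-V$ on $(-\infty,0)$ with the Dirichlet and the Neumann condition at $0$. Both have essential spectrum $[0,\infty)$ and finitely many negative eigenvalues, all simple. We write these eigenvalues as $-\nu_j^2$ for $H_D$ and $-\kappa_j^2$ for $H_N$, where
\[
\nu_1>\dots>\nu_m>0,\qquad \kappa_1>\dots>\kappa_n>0 .
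\]
The form domain of $H_D$ has codimension one in that of $H_N$. Hence the min--max principle gives
\begin{equation}\label{interlace}
m\le n\le m+1,\qquad \nu_j\le\kappa_j\quad(1\le j\le m).
\end{equation}
The negative index of $q_k$ is $\#\{j:\nu_j>k\}$ on $H^1_0(-\infty,0)$, and it is $\#\{j:\kappa_j>k\}$ on $H^1(-\infty,0)$.

Let $\mathcal K_D$ and $\mathcal K_N$ be the lists of angular frequencies, with multiplicity. For $M$, both are $(|l|)_{l\in\mathbb Z}$. For $S_\Theta$, they are $\mathcal K_D=(\pi l/\Theta)_{l\ge1}$ and $\mathcal K_N=(\pi l/\Theta)_{l\ge0}$.

\begin{lemma}\label{reduction}
On $M$ and on $S_\Theta$ we have
\begin{align}
N_D(\lambda)&\le\sum_{j=1}^m\#\{k\in\mathcal K_D:k<\nu_j\},\label{red-D}\\
N_N(\lambda)&\ge\sum_{j=1}^n\#\{k\in\mathcal K_N:k<\kappa_j\}.\label{red-N}
\end{align}
If $M$ is a disc, then \eqref{red-D} holds for all sufficiently negative $a$, and \eqref{red-N} holds for all $a<0$.
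\end{lemma}

\begin{proof}
The Dirichlet integral is conformally invariant. So if $Y(\theta)$ is a normalized angular eigenfunction of frequency $k$, then
\begin{equation}\label{separate}
Q(uY)=\int\left(|\dot u|^2+(k^2-\lambda f^2)|u|^2\right)\mathrm{d}t ,
\end{equation}
where the integral is over the range of $t$. Different angular modes are orthogonal for $Q$.

Suppose first that $M$ is an annulus. Extension by zero shows that the negative index of \eqref{separate} on $H^1_0(a,0)$ is at most that of $q_k$ on $H^1_0(-\infty,0)$. Summing over $k$ gives \eqref{red-D}. If $M$ is a disc, smooth functions supported away from the boundary and the pole are dense in $H^1_0$. Hence a maximal negative subspace for $Q$ can be chosen with support in $\{t>a\}$ once $a$ is sufficiently negative. The previous case then applies.

For \eqref{red-N}, choose a maximal negative subspace for $q_k$ in $H^1(-\infty,0)$. By density, we may assume that its elements have compact support in $(-\infty,0]$. For such $u$, the function $uY$, restricted to the surface, belongs to $H^1$, and $Q(uY)\le q_k(u)$. Indeed, for an annulus we discard a nonnegative integral over $t<a$, and for a disc we use $\lambda f^2\ge V$. Thus $Q(uY)<0$ for $u\ne0$, and in particular $u\mapsto uY$ is injective. Summing over $k$ gives \eqref{red-N}.
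\end{proof}

\subsection{Jost functions}

For $k\in\mathbb C$, let $u(t,k)$ be the solution on $[a,0]$ of
\begin{equation}\label{ode}
\ddot u=(k^2-V)u,\qquad u(a,k)=e^{ka},\quad \dot u(a,k)=ke^{ka},
\end{equation}
and put $u(t,k)=e^{kt}$ for $t<a$. The Jost functions
\[
F(k)=u(0,k),\qquad G(k)=\dot u(0,k)
\]
are entire, and they are real for real $k$.

\begin{lemma}\label{Jost}
The zeros of $F$ in $\re k>0$ are exactly $\nu_1,\dots,\nu_m$, and those of $G$ are exactly $\kappa_1,\dots,\kappa_n$. All of them are simple. Moreover, uniformly as $|k|\to\infty$ in $\re k\ge0$,
\begin{equation}\label{expansion}
F(k)=1-\frac Ik+O(|k|^{-2}),\qquad \frac{G(k)}k=1-\frac Ik+O(|k|^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
For $\re k>0$, the multiples of $u(\cdot,k)$ are the only square integrable solutions on $(-\infty,0)$. Therefore $F(k)=0$ if and only if $-k^2$ is an eigenvalue of $H_D$. By self-adjointness this forces $k>0$. The same argument applies to $G$ and $H_N$.

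For $k>0$ we have $\frac{\mathrm d}{\mathrm dt}(u\,\partial_k\dot u-\dot u\,\partial_ku)=2ku^2$. Integration gives
\[
F\,\partial_kG-G\,\partial_kF=2k\int_{-\infty}^0u^2\dd t>0,
\]
so the zeros are simple. The expansions are proved in Appendix A.
\end{proof}

\section{Trace inequalities and the Dirichlet eigenvalues}

We set
\[
\phi=e^{-kt}u,\qquad \chi=-\dot\phi=e^{-kt}(ku-\dot u).
\]
Then \eqref{ode} becomes the first order system
\begin{equation}\label{system}
\dot\phi=-\chi,\qquad \dot\chi=V\phi-2k\chi,\qquad \phi(a)=1,\quad\chi(a)=0,
\end{equation}
and $F(k)=\phi(0)$. The lower bound on $f'$ enters through the following estimate.

\begin{lemma}\label{energy}
Let $\beta\ge0$ and assume $p\ge\beta$ on $[a,0]$. Then $|F(k)|\le1$ whenever $\re k\ge-\beta/2$.
\end{lemma}

\begin{proof}
Let $E=|\phi|^2+|\chi|^2/V$. By \eqref{system} and $\dot V=2pV$,
\[
\dot E=-2\re(\bar\phi\chi)+2\re(\bar\chi\phi)-4\re k\,\frac{|\chi|^2}V-2p\,\frac{|\chi|^2}V=-(4\re k+2p)\frac{|\chi|^2}{V}\le0 .
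\]
Hence $|F(k)|^2\le E(0)\le E(a)=1$.
\end{proof}

\begin{remark}
The pair $\psi_1=V^{1/4}u$, $\psi_2=V^{-1/4}(ku-\dot u)$ solves the radial Dirac system
\[
\dot\psi_1=\left(k+\tfrac p2\right)\psi_1-\sqrt V\psi_2,\qquad \dot\psi_2=\sqrt V\psi_1-\left(k+\tfrac p2\right)\psi_2 ,
\]
and $E$ is a weighted norm of this spinor. For the flat unit disc, with $a=-\infty$ and $x=\sqrt\lambda$, one has $F(k)=\Gamma(k+1)(2/x)^kJ_k(x)$. For real $k\ge-\frac12$, Lemma \ref{energy} then reduces to the classical bound that follows from Poisson's integral for $J_k$.
\end{remark}

\begin{proposition}\label{upper}
Let $\beta\ge0$ and assume $p\ge\beta$ on $[a,0]$. Then
\begin{equation}\label{trace-D}
\sum_{j=1}^m(2\nu_j+\beta)\le I .
\end{equation}
\end{proposition}

\begin{proof}
Consider the Blaschke product of the half-plane $\re k>-\beta/2$,
\[
B(k)=\prod_{j=1}^m\frac{k-\nu_j}{k+\nu_j+\beta}.
\]
It has modulus one on the line $\re k=-\beta/2$, and it tends to $1$ at infinity. Since $F(\nu_j)=0$, the quotient $F/B$ is entire. By Lemma \ref{energy}, we have $|F/B|\le1$ on this line, and $\limsup|F/B|\le1$ as $|k|\to\infty$ in the half-plane. The maximum principle gives $|F/B|\le1$ on the whole half-plane. As $k\to+\infty$ along the real axis, \eqref{expansion} yields
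\[
1\ge\frac{F(k)}{B(k)}=1-\frac1k\Big(I-\sum_{j=1}^m(2\nu_j+\beta)\Big)+O(k^{-2}).
\]
This proves \eqref{trace-D}.
\end{proof}

The second trace inequality needs no assumption on $p$. It is the reverse Lieb--Thirring inequality of \cite{GGM,Schmincke} for the even extension of $V$. We include a proof for completeness.

\begin{proposition}\label{lower}
We have
\begin{equation}\label{trace-N}
\sum_{j=1}^m\nu_j+\sum_{j=1}^n\kappa_j\ge I .
\end{equation}
\end{proposition}

\begin{proof}
For $k=i\xi$ with $\xi$ real, equation \eqref{ode} has real coefficients. So $\im(\bar u\dot u)$ is constant, and its value at $t=a$ is $\xi$. Consequently
\begin{equation}\label{Wronskian}
|F(i\xi)G(i\xi)|\ge|\xi| .
\end{equation}
Define the meromorphic function
\[
h(k)=\frac{k}{F(k)G(k)}\prod_{j=1}^m\frac{k-\nu_j}{k+\nu_j}\prod_{j=1}^n\frac{k-\kappa_j}{k+\kappa_j}.
\]
By Lemma \ref{Jost}, it has no pole in $\re k>0$, and it tends to $1$ at infinity in $\re k\ge0$. By \eqref{Wronskian}, $|h(i\xi)|\le1$ for $\xi\ne0$. Hence $h$ has no pole on the imaginary axis, including at $k=0$. The maximum principle gives $|h|\le1$ in $\re k\ge0$. As $k\to+\infty$ along the real axis,
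\[
1\ge h(k)=1+\frac2k\Big(I-\sum_{j=1}^m\nu_j-\sum_{j=1}^n\kappa_j\Big)+O(k^{-2}),
\]
and \eqref{trace-N} follows.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{thm-D}.} For $x>0$, the number of integers $l$ with $|l|<x$ is $2\lceil x\rceil-1$, which is less than $2x+1$. By \eqref{H}, Proposition \ref{upper} applies with $\beta=1$. If $M$ is a disc, we take $a$ so negative that \eqref{red-D} holds. Using \eqref{I}, we get
\[
N_D(\lambda)\le\sum_{j=1}^m(2\nu_j+1)\le I\le\frac{\lambda|M|}{4\pi}
\]
for every $\lambda>0$. Since $N_D(\lambda)\ge j$ for $\lambda>\lambda_j$, the theorem follows by letting $\lambda\downarrow\lambda_j$.\qed

\section{The Neumann eigenvalues}

Under the first extra assumption of Theorem \ref{thm-N} ii), the interlacing \eqref{interlace} improves by a full unit of angular momentum.

\begin{lemma}\label{shift}
Assume $p\ge1$ and $p^2-\dot p\ge1$ on $[a,0]$. Then $\kappa_j\ge\nu_j+1$ for $1\le j\le m$.
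\end{lemma}

\begin{proof}
Fix $j$, and put $k=\nu_j$ and $u=u(\cdot,k)$. On $[a,0]$ define
\[
w=\frac{ku-\dot u}{\sqrt V}=\frac{e^{kt}\chi}{\sqrt V}.
\]
From \eqref{ode} and $\frac{\mathrm d}{\mathrm dt}\sqrt V=p\sqrt V$ we obtain
\begin{equation}\label{w1}
\dot w=-(k+p)w+\sqrt V\,u,\qquad \dot u=ku-\sqrt V\,w .
\end{equation}
Differentiating the first equation and substituting both, we find
\begin{equation}\label{w2}
\ddot w=\big((k+p)^2-\dot p-V\big)w .
\end{equation}
We have $w(a)=0$ and $\dot w(a)=\sqrt{V(a)}\,e^{ka}\ne0$, so $w$ does not vanish identically on any interval. Since $u(0)=0$, equation \eqref{w1} also gives
\begin{equation}\label{w3}
\dot w(0)=-(k+p(0))\,w(0).
\end{equation}

The function $u$ is the $j$-th eigenfunction of $H_D$, and it is positive on $(-\infty,a]$. By Sturm's oscillation theorem, it has $j-1$ zeros in $(a,0)$. Thus $\phi=e^{-kt}u$ has $j$ zeros in $(a,0]$. By Rolle's theorem, $\chi=-\dot\phi$ has at least $j-1$ zeros in $(a,0)$. We can therefore choose zeros $a=s_1<s_2<\dots<s_j<0$ of $w$, and we put $s_{j+1}=0$.

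For $1\le i\le j$, let $w_i$ equal $w$ on $[s_i,s_{i+1}]$ and zero elsewhere. Then $w_i\in H^1(-\infty,0)$. Integrating by parts and using \eqref{w2}, we get
\[
q_{k+1}(w_i)=\big[w\dot w\big]_{s_i}^{s_{i+1}}-\int_{s_i}^{s_{i+1}}\Big(2k(p-1)+\big(p^2-\dot p-1\big)\Big)w^2\dd t .
\]
The integral is nonnegative by assumption. The boundary term vanishes for $i<j$, and it is nonpositive for $i=j$ by \eqref{w3}. The supports of the $w_i$ have disjoint interiors. Hence $q_{k+1}\le0$ on their $j$-dimensional span. By the min--max principle, the $j$-th eigenvalue of $H_N$ is at most $-(k+1)^2$. This means $\kappa_j\ge\nu_j+1$.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{thm-N}.} By \eqref{red-N},
\[
N_N(\lambda)\ge\mathcal N:=\sum_{j=1}^n\big(2\lceil\kappa_j\rceil-1\big).
\]
We use the elementary inequalities
\begin{equation}\label{round}
2\lceil x\rceil-1\ge\max\{1,2x-1\}\ge x,\qquad x>0 .
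\end{equation}
Suppose $f'\ge\beta\ge1$. Applying \eqref{round}, \eqref{trace-N}, \eqref{trace-D} and \eqref{interlace} in turn, we obtain
\begin{equation}\label{main-N}
\mathcal N\ge2\sum_{j=1}^n\kappa_j-n\ge2I-2\sum_{j=1}^m\nu_j-n\ge I+\beta m-n\ge I+(\beta-1)m-1 .
\end{equation}

\begin{enumerate}[label=\roman*), leftmargin=*]
\item With $\beta=1$, inequality \eqref{main-N} gives $N_N(\lambda)\ge I-1$. If $M$ is a disc, we let $a\to-\infty$. By \eqref{I},
\[
N_N(\lambda)\ge\frac{\lambda|M|}{4\pi}-1 .
\]
Taking $\lambda=\mu_j$ and using $N_N(\mu_j)\le j$, we get $\mu_j\le4\pi(j+1)/|M|$.

\item We claim that $\mathcal N\ge I$ in both cases.

Suppose that $f'^2-ff''\ge1$, which is the condition $p^2-\dot p\ge1$. By Lemma \ref{shift}, we have $2\kappa_j-1\ge\kappa_j+\nu_j$ for $j\le m$. For $j>m$ we use the last inequality in \eqref{round}. Then \eqref{trace-N} gives
\[
\mathcal N\ge\sum_{j=1}^m(\kappa_j+\nu_j)+\sum_{m<j\le n}\kappa_j\ge I .
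\]

Suppose instead that $f'\ge2$. If $m\ge1$, the claim is \eqref{main-N} with $\beta=2$. If $m=0$, then $\mathcal N\ge\sum_j\kappa_j\ge I$ by \eqref{round} and \eqref{trace-N}.

As in part i), it follows that $N_N(\lambda)\ge\lambda|M|/4\pi$ for every $\lambda>0$. The choice $\lambda=\mu_j$ gives $\mu_j\le4\pi j/|M|$.\qed
\end{enumerate}

\medskip
\noindent\textbf{Proof of Corollary \ref{cor-K}.} On the disc we have $f'(0)=1$ and $f''=-Kf\ge0$. So \eqref{H} holds on the disc and on every concentric annulus in it. Theorems \ref{thm-D} and \ref{thm-N} i), together with $\mu_0=0$, give the first assertion.

The function $f'^2-ff''=f'^2+Kf^2$ equals $1$ at the pole, and its derivative in $r$ is $K'f^2$. If $K$ is nondecreasing, this function is at least $1$, and Theorem \ref{thm-N} ii) applies.\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor-rho}.} Suppose first that $\rho$ is smooth on $\overline\Omega$. The eigenvalues are then those of the metric $\rho\,|\mathrm{d}x|^2$, whose area is $\int_\Omega\rho\dd x$. With $s=|x|$, this metric has the form \eqref{metric} with $\mathrm{d}r=\sqrt\rho\dd s$ and $f=s\sqrt\rho$. Hence
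\[
f'=1+\frac{s}{2\rho}\frac{\mathrm{d}\rho}{\mathrm{d}s}\ge1,
\]
and Theorems \ref{thm-D} and \ref{thm-N} i) apply.

In general, one-sided mollification gives smooth positive nondecreasing radial functions $\rho_\varepsilon^-\le\rho\le\rho_\varepsilon^+$ a.e., which converge to $\rho$ in $L^1(\Omega)$. When $\Omega$ is a disc, we can take them constant near the origin. By the min--max principle,
\[
\lambda_j(\rho)\ge\lambda_j(\rho^+_\varepsilon),\qquad \mu_{j-1}(\rho)\le\mu_{j-1}(\rho^-_\varepsilon).
\]
We apply the smooth case and let $\varepsilon\to0$.\qed

\section{Sectors}

On a sector, the rounding of the angular frequencies is favorable for both boundary conditions. So no shift of the half-plane is needed.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm-S}.} We have $|S_\Theta|=\Theta|M|/2\pi$, and for $x>0$,
\[
\#\{l\ge1:\pi l/\Theta<x\}\le\frac{\Theta x}\pi\le\#\{l\ge0:\pi l/\Theta<x\}.
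\]
By \eqref{interlace} and \eqref{trace-N}, $2\sum_j\kappa_j\ge I$ for every profile $f$. Hence \eqref{red-N} gives
\[
N_N(\lambda)\ge\frac\Theta\pi\sum_{j=1}^n\kappa_j\ge\frac{\Theta}{2\pi}I .
\]
Letting $a\to-\infty$ if $M$ is a disc, we obtain $N_N(\lambda)\ge\lambda|S_\Theta|/4\pi$ from \eqref{I}.

If $f'\ge0$, Proposition \ref{upper} with $\beta=0$ gives $2\sum_j\nu_j\le I$. Hence \eqref{red-D} gives
\[
N_D(\lambda)\le\frac\Theta\pi\sum_{j=1}^m\nu_j\le\frac\Theta{2\pi}I\le\frac{\lambda|S_\Theta|}{4\pi}.
\]
The eigenvalue bounds follow by taking $\lambda=\mu_j(S_\Theta)$ and $\lambda\downarrow\lambda_j(S_\Theta)$, respectively.\qed

\appendix
\section{Expansion of the Jost functions}

We prove \eqref{expansion}. Let $\re k\ge0$ and $|k|\ge1$. All implied constants depend only on $a$ and $V$, and all estimates are uniform in $t\in[a,0]$. Integrating \eqref{system} gives
\begin{align}
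\chi(t)&=\int_a^te^{-2k(t-s)}V(s)\phi(s)\dd s,\label{A1}\\
\phi(t)&=1-\int_a^t\frac{1-e^{-2k(t-s)}}{2k}V(s)\phi(s)\dd s .\label{A2}
\end{align}
The fraction in \eqref{A2} has modulus at most $1/|k|$. Gronwall's inequality yields $|\phi|\le e^{2I}$. Therefore $\phi=1+O(|k|^{-1})$ by \eqref{A2}, and $\chi=O(1)$ by \eqref{A1}. An integration by parts in \eqref{A1} gives
\[
2k\chi(t)=V(t)\phi(t)-e^{-2k(t-a)}V(a)-\int_a^te^{-2k(t-s)}\big(\dot V\phi-V\chi\big)\dd s=O(1),
\]
so that $\chi=O(|k|^{-1})$. Evaluating \eqref{A2} at $t=0$, we obtain
\[
F(k)=1-\frac1{2k}\int_a^0V\phi\dd s+\frac{\chi(0)}{2k}=1-\frac Ik+O(|k|^{-2}).
\]
Finally, $G(k)=kF(k)-\chi(0)$, which gives the second expansion in \eqref{expansion}.\qed

\end{document}
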